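\documentclass[12pt]{article}

\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\bin}{bin}
\DeclareMathOperator{\In}{in}
\DeclareMathOperator{\Out}{out}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\Kcal}{{\cal K}}
\newcommand{\Pcal}{{\cal P}}
\newcommand{\Qcal}{{\cal Q}}
\newcommand{\Scal}{{\cal S}}
\newcommand{\Vcal}{{\cal V}}
\newcommand{\Ical}{{\cal I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tran}{^{\top}}

\title{Optimization with a Knapsack Constraint: \\
The Convex Hull to Within $\eps$ in Fully Polynomial Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study linear relaxations of the set of $x\in\{0,1\}^n$ that satisfy one
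knapsack constraint. Optimization over this set has a fully polynomial
approximation scheme, and a question going back to Van Vyve and Wolsey is
whether a single linear program, independent of the objective, can match that
scheme. We show that it can. Every knapsack polytope is within distance $\eps$
of a relaxation with an extended formulation of size polynomial in $n$ and
$1/\eps$, and the formulation can be written down in polynomial time. This gives
integrality gap $1+\eps$ for both the packing and the covering problem. The best
earlier bounds that we know of are size $n^{O(1/\eps)}$ for packing, and
quasi-polynomial size with gap $2+\eps$ for covering. The proof takes an
exponentially large disjunctive representation, aggregates its terms by a
specially designed hash function, and eliminates its variables. The result
extends to weight-constrained paths in acyclic graphs and to separable quadratic
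costs with switching variables.
\end{abstract}

\section{Introduction}

The subject of this paper is the set of vectors $x\in\{0,1\}^n$ that satisfy a
single inequality $w\tran x\le b$ or $w\tran x\ge d$, where $w\ge0$. These are
called {\em packing\/} and {\em covering\/} knapsack constraints. After
complementing variables, every inequality in a binary program has this form.
Covering constraints are also a basic substructure in capacitated network design
\cite{CFLP} and, together with switching variables, in fixed-charge flow
problems \cite{BM}.

To use such a constraint inside a larger linear program, one would like to
describe the polytope
\[
\Kcal^{\le}:=\conv\{x\in\{0,1\}^n: w\tran x\le b\}
\quad\mbox{or}\quad
\Kcal^{\ge}:=\conv\{x\in\{0,1\}^n: w\tran x\ge d\}.
\]
An {\em extended formulation\/} of a polyhedron is a linear system, possibly with
auxiliary variables, that projects onto it. Its {\em size\/} is the number of
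variables and constraints. Exact extended formulations of knapsack polytopes can
require size $2^{\Omega(\sqrt n)}$ \cite{PV}. The problem is therefore to find a
small relaxation whose optimal value is within a factor $1+\eps$ of the true
value for all nonnegative objectives at once.

For any one objective, a solution of this quality can be computed in time
polynomial in the input length and $1/\eps$ \cite{IK,KPP}. Van Vyve and Wolsey
\cite{VW} asked for a polyhedral counterpart of this fact. For packing,
Bienstock \cite{Bienstock} gave a disjunctive formulation of size
$n^{O(1/\eps)}$, and the Lasserre hierarchy gives semidefinite relaxations of
comparable size \cite{KMN}. Auxiliary variables cannot be avoided \cite{FS}. To
our knowledge it has remained open whether the size can be polynomial in both
$n$ and $1/\eps$. Less is known for covering. The exponentially many knapsack
cover inequalities of Carr, Fleischer, Leung and Phillips \cite{CFLP} give
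integrality gap 2. Bienstock and McClosky \cite{BM} obtain gap $1+\eps$ in
polynomial size for fixed $\eps$, but their formulation depends on the
objective. Without that dependence, the best bound we know of is due to Bazzi,
Fiorini, Huang and Svensson \cite{BFHS}, who obtain gap $2+\eps$ in size
$(1/\eps)^{O(1)}n^{O(\log n)}$; see also \cite{FHW}. Their work leaves open
whether any constant gap is possible in polynomial size.

Our main result answers both questions. We construct relaxations of size
polynomial in $n$ and $1/\eps$ that lie within distance $\eps$ of $\Kcal^\le$
and $\Kcal^\ge$. The outline of the proof resembles that of Anstreicher and Burer
\cite{AB}, who determined the convex hull for quadratic optimization with two
switching variables. They write a disjunctive representation whose pieces have
known hulls, project out auxiliary variables, and then show that most of the
semidefinite conditions can be discarded without enlarging the projection. Their
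disjunction has four terms and their reduction is exact. Ours has exponentially
many terms, so the last step needs different tools, and the projection is
allowed to grow by $\eps$.

In Section \ref{sec:disj} we recall the exact disjunctive representation, which
has a variable $\mu_e(r)$ for every decision $e$ and every value $r$ of the
weight accumulated before it. We work with weight-constrained paths in an
acyclic graph, since this covers packing and covering together. In Section
\ref{sec:elim} we aggregate the constraints over sets of values of $r$, called
cells, and eliminate $\mu$. Most of the work is in Section \ref{sec:cells},
where we show that polynomially many cells suffice. They are the level sets of a
hash function, designed so that the bound on its collision probability is itself
implied by the aggregated constraints. Section \ref{sec:appl} derives the
integrality gaps, including one for quadratic costs with switching variables.
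Finally, Section \ref{sec:interp} interprets the proof in terms of
communication protocols and discusses the limits of the result. The degree of
our polynomial bound is large, and the formulation is not proposed as a
computational tool.

\medskip

\noindent{\bf Notation.} We write $\one_U$ for the indicator function of a set
$U$, and $[E]$ for the number that is 1 if the statement $E$ holds and 0
otherwise. Convex and conic hulls are denoted $\conv$ and $\cone$, with
$\cone\emptyset=\{0\}$. The field with 31 elements is $\Fbb$. For a positive
integer $L$ we let $R:=\{0,1,\dots,2^L-1\}$. The binary digits of
$r=\sum_i r_i2^i\in R$ form the vector $\bin(r):=(r_0,\dots,r_{L-1})$, which we
regard as an element of $\Rbb^L$ or of $\Fbb^L$ as needed. The arcs entering and
leaving a node $v$ are $\In(v)$ and $\Out(v)$.

\section{The disjunctive convex hull}\label{sec:disj}

Consider an acyclic directed graph with arc set $A$, source $\sigma$ and sink
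$\tau\neq\sigma$, and let $m:=|A|$. Parallel arcs are allowed, and every node is
assumed to lie on a $\sigma$--$\tau$ path. Nodes other than $\sigma$ and $\tau$
are {\em inner\/} nodes. We are given nonnegative integer weights $w_e$,
$e\in A$, and a nonnegative integer budget $b$, all less than $2^L$. A
$\sigma$--$\tau$ path $\pi$ is {\em feasible\/} if its weight $w(\pi)$ is at
most $b$. We assume that a feasible path exists and define
\[
\Pcal:=\conv\{\one_\pi:\pi\mbox{ is a feasible path}\}\subset\Rbb^A.
\]
To obtain $\Kcal^\le$, take nodes $0,\dots,n$ with two arcs from $i-1$ to $i$,
one of weight $w_i$ for $x_i=1$ and one of weight 0 for $x_i=0$, and project
onto the arcs of the first kind. To obtain $\Kcal^\ge$, exchange the two weights
and let $b=\sum_iw_i-d$.

We form a disjunction, in the sense of Balas \cite{Balas}, on the weight $r$
that a path has accumulated when it reaches the arc $e$. This weight lies in
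\[
\Omega_e:=\{r\in R: r+w_e\le b\}.
\]
Introduce a variable $\mu_e(r)$ for each $r\in\Omega_e$, and for
$\psi:\Omega_e\to\Rbb$ write
\[
\mu_e[\psi]:=\sum_{r\in\Omega_e}\mu_e(r)\psi(r).
\]
A function $\varphi:R\to\Rbb$ gives two functions on $\Omega_e$, its values
before and after the arc:
\[
\varphi^-(r):=\varphi(r),\qquad \varphi^+(r):=\varphi(r+w_e).
\]
The arc will always be clear from the context. The next theorem is the standard
polyhedral form of dynamic programming \cite{MRC}; we include the short proof.

\begin{theorem}\label{thm:disj}
$\Pcal$ is the projection onto $x$ of the set of $(x,\mu)$ satisfying
\begin{subequations}\label{eq:disj}
\begin{align}
&x_e=\mu_e[1]\ \ \forall\ e\in A,\qquad \sum_{e\in\Out(\sigma)}x_e=1,
   \label{eq:mass}\\
&\sum_{e\in\In(v)}\mu_e[\one_{\{r\}}^+]=\sum_{e\in\Out(v)}\mu_e[\one_{\{r\}}^-]
   \ \ \forall\mbox{ inner }v,\ r\in R, \label{eq:cons}\\
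&\mu_e(r)\ge0\ \ \forall\ e\in A,\ r\in\Omega_e. \label{eq:nonneg}
\end{align}
\end{subequations}
\end{theorem}

\begin{proof}
Given a feasible path, set $\mu_e(r)=1$ if $e$ is on the path and the arcs
before $e$ have total weight $r$, and set $\mu_e(r)=0$ otherwise. This satisfies
\eqref{eq:disj}. Conversely, regard $\mu_e(r)$, for $e=(u,v)$, as the flow on an
arc from $(u,r)$ to $(v,r+w_e)$. This network is acyclic, so a solution of
\eqref{eq:disj} is a convex combination of paths, each from some $(\sigma,r)$ to
some $(\tau,r')$ with $r'\le b$. Such a path projects to a $\sigma$--$\tau$ path
of weight $r'-r\le b$.
\end{proof}

\section{\boldmath Eliminating $\mu$}\label{sec:elim}

The number of variables in \eqref{eq:disj} can be exponential in $L$. In this
section we weaken \eqref{eq:cons} and \eqref{eq:nonneg} so that they involve
$\mu$ only through certain sums, after which $\mu$ can be removed.

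Let $\Vcal$ be a nonempty family of linear maps $\Fbb^L\to\Fbb^k$, to be chosen
in Section \ref{sec:cells}. A {\em cell\/} is a set of the form
\[
U=\{r\in R: V\bin(r)=\beta\},\qquad V\in\Vcal,\ \beta\in\Fbb^k.
\]
There are at most $31^k|\Vcal|$ cells, and the cells of any one map partition
$R$. For an arc $e$ and cells $U,U'$, define
\begin{align*}
\Omega_e(U,U')&:=\{r\in\Omega_e: r\in U,\ r+w_e\in U'\},\\
p_e(r)&:=(1,\bin(r),\bin(r+w_e))\in\Rbb^{2L+1},\\
K_e(U,U')&:=\cone\{p_e(r):r\in\Omega_e(U,U')\}.
\end{align*}
Let $\Qcal(\Vcal)$ be the projection onto $x$ of the set of $(x,\mu)$
satisfying
\begin{subequations}\label{eq:agg}
\begin{align}
&x_e=\mu_e[1]\ \ \forall\ e\in A,\qquad \sum_{e\in\Out(\sigma)}x_e=1,
   \label{eq:aggmass}\\
&\sum_{e\in\In(v)}\mu_e[\one_U^+]=\sum_{e\in\Out(v)}\mu_e[\one_U^-]
   \ \ \forall\mbox{ inner }v,\mbox{ cells }U, \label{eq:aggcons}\\
&\sum_{r\in\Omega_e(U,U')}\mu_e(r)\,p_e(r)\in K_e(U,U')
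   \ \ \forall\ e\in A,\mbox{ cells }U,U'. \label{eq:aggcone}
\end{align}
\end{subequations}
In \eqref{eq:agg} the individual variables $\mu_e(r)$ may be negative.

\begin{theorem}\label{thm:elim}
We have $\Pcal\subseteq\Qcal(\Vcal)\subseteq[0,1]^A$, and every
$x\in\Qcal(\Vcal)$ is a unit flow from $\sigma$ to $\tau$. An extended
formulation of $\Qcal(\Vcal)$ can be constructed in time polynomial in $m$, $L$,
$|\Vcal|$ and $31^k$.
\end{theorem}

\begin{proof}
System \eqref{eq:disj} implies \eqref{eq:agg}, so $\Pcal\subseteq\Qcal(\Vcal)$.
Denote the sum in \eqref{eq:aggcone} by $\xi_e(U,U')$ and its first coordinate
by $\lambda_e(U,U')$, which is nonnegative. Fix $V_0\in\Vcal$. With $W$ and $W'$
ranging over the cells of $V_0$, we have
\[
\mu_e[1]=\sum_{W,W'}\lambda_e(W,W'),\quad
\mu_e[\one_U^-]=\sum_{W'}\lambda_e(U,W'),\quad
\mu_e[\one_U^+]=\sum_{W}\lambda_e(W,U).
\]
In particular $x\ge0$. Summing \eqref{eq:aggcons} over the cells of $V_0$ shows
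that $x$ is a unit flow, and then $x\in[0,1]^A$ because the graph is acyclic.

The same equations show that \eqref{eq:agg} involves $\mu_e$ only through the
vector $\xi_e$ that lists all of the $\xi_e(U,U')$. We can write
$\xi_e=\sum_{r\in\Omega_e}\mu_e(r)q_e(r)$, where $q_e(r)$ is the 0/1 vector that
lists all of the $[r\in\Omega_e(U,U')]\,p_e(r)$. As $\mu_e$ varies freely,
$\xi_e$ ranges over the span of the vectors $q_e(r)$, which is the column space
of
\[
\Gamma_e:=\sum_{r\in\Omega_e}q_e(r)q_e(r)\tran .
\]
We may therefore delete $\mu_e$ and impose $\xi_e=\Gamma_e\zeta_e$, where
$\zeta_e$ is a free vector of the same length as $\xi_e$. It remains to
represent the cones $K_e(U,U')$ and to compute $\Gamma_e$.

Let $U,U'$ be cells of $V,V'$. Read the digits of $r$ starting from the least
significant one, and produce those of $r+w_e$ by ordinary addition. After each
digit, record the carry, whether the digits of $r+w_e$ produced so far form a
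number no larger than the corresponding digits of $b$, and the partial sums of
$V\bin(r)$ and $V'\bin(r+w_e)$. These records are the nodes of a layered graph
with $L+1$ layers and at most $4\cdot31^{2k}$ nodes per layer. The last record
determines whether $r\in\Omega_e(U,U')$. Hence the elements of $\Omega_e(U,U')$
correspond one-to-one to the paths from the initial node to a known set of final
nodes, and $p_e(r)$ is a linear function of the incidence vector of the path. By
flow decomposition, $K_e(U,U')$ is the image under this function of the cone of
nonnegative flows from the initial node to those final nodes.

Each entry of $\Gamma_e$ counts the $r\in\Omega_e$ such that $r$ lies in two
given cells, $r+w_e$ lies in two given cells, and at most two given digits of
these numbers equal one. This is a number of paths in a layered graph of the
same kind, with four partial sums in place of two. It is at most $2^L$ and can
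be computed layer by layer.
\end{proof}

\section{Reducing to polynomially many cells}\label{sec:cells}

If every singleton is a cell, then \eqref{eq:agg} is equivalent to
\eqref{eq:disj} and $\Qcal(\Vcal)=\Pcal$. In this section we show that
polynomially many cells bring $\Qcal(\Vcal)$ within $\eps$ of $\Pcal$.

A valid inequality for $\Pcal$ can be derived from \eqref{eq:disj} by using the
value functions of a dynamic program as multipliers for \eqref{eq:cons}. For an
objective with small integer coefficients these are step functions of $r$ with
few steps. However, the positions of the steps depend on the objective, and
\eqref{eq:aggcons} only admits multipliers that are linear combinations of
indicators of cells. We will construct, for each dyadic interval, such a
combination that behaves in \eqref{eq:agg} almost like the indicator of the
interval.

\subsection{Inequalities that survive aggregation}

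For $\varphi,\psi:R\to\Rbb$, write $\varphi\preceq\psi$ if $\psi-\varphi$ is a
nonnegative linear combination of indicators of cells. This relation is
transitive, and it is preserved by sums and nonnegative multiples. Nonnegative
constants are $\succeq0$, since the cells of one map partition $R$. The relation
is stronger than the pointwise inequality $\varphi\le\psi$, which would be of no
use to us because $\mu$ has no sign.

\begin{lemma}\label{lem:product}
Let $(x,\mu)$ satisfy \eqref{eq:agg}, let $e\in A$, and let
$\varphi,\psi\succeq0$.
\begin{enumerate}
\item[(i)] If $\ell(r)$ is a linear function of $p_e(r)$ that is nonnegative on
$\Omega_e$, then $\mu_e[\varphi^-\psi^+\ell]\ge0$.
\item[(ii)] If $\varphi\preceq\alpha$ and $\psi\preceq\alpha'$ for constants
$\alpha,\alpha'$, then $0\le\mu_e[\varphi^-\psi^+]\le\alpha\alpha' x_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
By linearity it is enough to prove (i) for $\varphi=\one_U$ and
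$\psi=\one_{U'}$, and then it follows from \eqref{eq:aggcone}. Taking $\ell=1$
gives the lower bound in (ii). The upper bound follows by applying the lower
bound to both terms on the right side of
$\alpha\alpha'-\varphi^-\psi^+=(\alpha-\varphi)^-\alpha'+\varphi^-(\alpha'-\psi)^+$.
\end{proof}

\subsection{A hash function with backup copies}

Let $T$ be a positive integer, to be fixed in Section \ref{sub:final}, and put
\[
\delta:=L\,(3/4)^T.
\]
Identify $z\in\Fbb^L$ with the sequence $z(0),z(1),\dots$ obtained by appending
zeros. We call the indices of such a sequence {\em addresses}. For a
{\em seed\/} $s=(s_1,\dots,s_T)\in\Fbb^T$, let $z_0:=z$, and for $t=1,\dots,T$
and $a\ge0$ define
\begin{equation}\label{eq:hash}
\begin{aligned}
z_t(2a)&:=z_{t-1}(4a)+s_t\,z_{t-1}(4a+1)+s_t^2\,z_{t-1}(4a+2)+s_t^3\,z_{t-1}(4a+3),\\
z_t(2a+1)&:=z_{t-1}(a).
\end{aligned}
\end{equation}
Thus the even entries compress the previous sequence, and the odd entries keep a
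backup copy of it. Each $z_t(a)$ is a linear form in $z$ whose coefficients
depend only on $s_1,\dots,s_t$, and this form is zero for $a\ge2^tL$. The hash
value of $z$ is
\[
H_sz:=(z_0(0),z_1(0),\dots,z_T(0))\in\Fbb^{T+1}.
\]

To show that $H_sz$ is rarely zero when $z\ne0$, we follow one nonzero entry
through \eqref{eq:hash}. The {\em block\/} of an address $a$ consists of the
four addresses $4\lfloor a/4\rfloor,\dots,4\lfloor a/4\rfloor+3$. A {\em route\/}
is a sequence $\rho=(a_0,\dots,a_T)$ with
\[
0\le a_0<L,\qquad a_t\in\{2\lfloor a_{t-1}/4\rfloor,\ 2a_{t-1}+1\}\quad(t=1,\dots,T).
\]
There are $2^TL$ routes. Fix $0\le i<L$. If $z(i)\ne0$, the {\em actual route\/}
of $(s,z)$ starts at $a_0=i$ and continues by
\[
a_t:=\begin{cases}
2\lfloor a_{t-1}/4\rfloor&\mbox{if }z_t(2\lfloor a_{t-1}/4\rfloor)\ne0,\\
2a_{t-1}+1&\mbox{otherwise.}
\end{cases}
\]
By induction, $z_t(a_t)\ne0$ for every $t$. Define $\Phi_t(s,z):=a_t$ if
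$z(i)\ne0$ and none of $a_0,\dots,a_t$ is zero, and $\Phi_t(s,z):=0$ in all
other cases. Note that $\Phi_t$ depends on $s$ only through $s_1,\dots,s_t$.

\begin{lemma}\label{lem:drift}
For all $z$ and $s$, and for $0\le t<T$,
\begin{subequations}
\begin{align}
\tfrac34\,\Phi_t(s,z)-\tfrac1{31}\sum_{s_{t+1}\in\Fbb}\Phi_{t+1}(s,z)&\ge0,
   \label{eq:drift}\\
\Phi_T(s,z)-[z(i)\ne0]\,[H_sz=0]&\ge0. \label{eq:end}
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
If $\Phi_t=0$, then $\Phi_{t+1}=0$ for every $s_{t+1}$. Suppose that
$\Phi_t=a\ge1$. The entries of $z_t$ in the block of $a$ are not all zero, so
$z_{t+1}(2\lfloor a/4\rfloor)$ is a nonzero polynomial in $s_{t+1}$ of degree at
most three. For at least 28 values of $s_{t+1}$ we therefore have
$a_{t+1}\le a/2$, and for every value we have $a_{t+1}\le2a+1\le3a$. The average
of $\Phi_{t+1}$ is at most $(14a+9a)/31<3a/4$, which proves \eqref{eq:drift}.

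If $z(i)\ne0$ and $H_sz=0$, then $z_t(a_t)\ne0=z_t(0)$ for all $t$. Hence no
$a_t$ is zero, and $\Phi_T=a_T\ge1$. This proves \eqref{eq:end}.
\end{proof}

We can now choose the cells. For a seed $s$ and a route $\rho=(a_0,\dots,a_T)$,
let $V_{s,\rho}$ be the linear map that sends $z$ to the list consisting of
$H_sz$ and, for $t=0,\dots,T$, the four entries of $z_t$ in the block of $a_t$.
For $0\le j\le L$, let $D_j:\Fbb^L\to\Fbb^L$ replace the coordinates
$0,\dots,j-1$ by zero. From now on,
\begin{equation}\label{eq:family}
\Vcal:=\{V_{s,\rho}D_j: s\mbox{ a seed},\ \rho\mbox{ a route},\ 0\le j\le L\}.
\end{equation}
For this family $k=5(T+1)$ and $|\Vcal|\le62^TL(L+1)$, and all of the maps can
be computed from \eqref{eq:hash} in time polynomial in $L$ and $2^T$.

\subsection{Substitutes for the indicators of dyadic intervals}

A {\em dyadic interval of order $j$}, where $0\le j\le L$, is a set
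$I=\{r\in R: r_i=\bar r_i\mbox{ for }j\le i<L\}$ with $\bar r\in R$. Define
\[
z_I(r):=D_j(\bin(r)-\bin(\bar r))\in\Fbb^L,\qquad
h_I(r):=31^{-T}\sum_{s\in\Fbb^T}[H_sz_I(r)=0].
\]
For $j\le i<L$ let $d_{I,i}(r):=[r_i\ne\bar r_i]$, and let $d_I$ be the sum of
these functions. Then $d_I$ is a real affine function of $\bin(r)$ that is zero
on $I$ and at least one elsewhere in $R$. The function $h_I$ is our substitute
for $\one_I$. It equals one on $I$, and in particular $h_R=1$. The next lemma
says that it is small outside $I$, in the strong sense of the relation
$\preceq$. This is the central step of the paper.

\begin{lemma}\label{lem:key}
Let $I$ be a dyadic interval of order $j$. Then $0\preceq h_I\preceq1$, and
$0\preceq h_I\,d_{I,i}\preceq\delta$ for $j\le i<L$.
\end{lemma}

\begin{proof}
Throughout the proof $z$ stands for $z_I(r)$, so that every function of $z$ is a
function of $r$. Call such a function {\em local\/} if, for some seed $s$ and
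route $\rho$, it is determined by $V_{s,\rho}z$. The vector $V_{s,\rho}z$
differs from $V_{s,\rho}D_j\bin(r)$ by a constant. A local function is therefore
constant on each cell of one map in $\Vcal$, and so every nonnegative local
function is $\succeq0$.

For each seed, $[H_sz=0]$ and $[H_sz\ne0]$ are local, and averaging over the
seeds gives $0\preceq h_I\preceq1$. Now fix $i$ with $j\le i<L$, and note that
$d_{I,i}=[z(i)\ne0]$. If $\rho$ starts at $i$, then $z(i)$ is an entry of
$V_{s,\rho}z$. Hence $[z(i)\ne0]\,[H_sz=0]$ is local, and
$h_I\,d_{I,i}\succeq0$.

We claim that the left sides of \eqref{eq:drift} and \eqref{eq:end} are
$\succeq0$. Fix $s$ and $t<T$, and let $\Psi(z)$ be the left side of
\eqref{eq:drift}. For each initial segment $\omega=(a_0,\dots,a_t)$ of a route
with $a_0=i$, let
\[
\chi_\omega(z):=[\,z(i)\ne0\mbox{ and the actual route of $(s,z)$ begins with }\omega\,].
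\]
Since $\Psi$ vanishes when $z(i)=0$, we have $\Psi=\sum_\omega\chi_\omega\Psi$.
Each term is nonnegative by Lemma \ref{lem:drift}, and we check that it is
local. Let $\rho$ be any route that extends $\omega$. Then $V_{s,\rho}z$
contains $z(i)$ and the entries of $z_l$ in the block of $a_l$ for
$l=0,\dots,t$. By \eqref{eq:hash}, the blocks with $l<t$ determine the values
$z_{l+1}(2\lfloor a_l/4\rfloor)$, and so they determine $\chi_\omega(z)$. When
$\chi_\omega(z)=1$, the value $\Phi_t$ is determined by $\omega$. The block with
$l=t$ then determines $a_{t+1}$, and hence $\Phi_{t+1}$, for each of the 31
choices of $s_{t+1}$. Thus $\chi_\omega\Psi$ is local, and $\Psi\succeq0$.

For \eqref{eq:end} we split in the same way according to the whole actual route
$\rho$. The vector $V_{s,\rho}z$ determines $\chi_\rho(z)$ and contains $H_sz$,
while $\Phi_T$ is determined by $\rho$ when $\chi_\rho(z)=1$. Each term is again
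nonnegative and local, which proves the claim.

Let $\bar\Phi_t$ be the average of $\Phi_t(s,z)$ over all seeds. Averaging the
relations in the claim gives
\[
h_I\,d_{I,i}\ \preceq\ \bar\Phi_T\ \preceq\ \tfrac34\bar\Phi_{T-1}\ \preceq\
\cdots\ \preceq\ (\tfrac34)^T\bar\Phi_0 .
\]
Finally, $\bar\Phi_0=i\,[z(i)\ne0]$ is local and at most $L$, so
$\bar\Phi_0\preceq L$.
\end{proof}

We need two consequences. The first is that the substitutes for the intervals of
a partition nearly sum to one.

\begin{lemma}\label{lem:partition}
If $\Ical$ is a partition of $R$ into at most $M$ dyadic intervals, then
\[
1\ \preceq\ \sum_{I\in\Ical}h_I\ \preceq\ 1+2M\delta.
\]
\end{lemma}

\begin{proof}
Let $I$ have order $j\ge1$, and let $I_0$ and $I_1$ be its halves, on which
digit $j-1$ is 0 and 1 respectively. If $r\in R$ has $r_{j-1}=0$, then
$z_{I_0}(r)=z_I(r)$, $d_{I_0,j-1}(r)=0$ and $d_{I_1,j-1}(r)=1$. The case
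$r_{j-1}=1$ is symmetric. It follows that
\[
h_{I_0}+h_{I_1}-h_I=h_{I_0}d_{I_0,j-1}+h_{I_1}d_{I_1,j-1}
\]
on all of $R$, and Lemma \ref{lem:key} gives
$0\preceq h_{I_0}+h_{I_1}-h_I\preceq2\delta$. The partition $\Ical$ arises from
$\{R\}$ by fewer than $M$ halvings, and $h_R=1$.
\end{proof}

The second consequence is that almost no mass can move between two intervals
unless an actual value of $r$ does so. Call a pair $(I,J)$ of dyadic intervals
{\em compatible with $e$\/} if some $r\in\Omega_e$ has $r\in I$ and
$r+w_e\in J$.

\begin{lemma}\label{lem:incompatible}
Let $(x,\mu)$ satisfy \eqref{eq:agg}. If $(I,J)$ is not compatible with $e$,
then $\mu_e[h_I^-h_J^+]\le2L\delta\,x_e$.
\end{lemma}

\begin{proof}
The function $\ell:=d_I^-+d_J^+-1$ is linear in $p_e(r)$, and it is nonnegative
on $\Omega_e$ by assumption. Lemma \ref{lem:product}(i) gives
\[
\mu_e[h_I^-h_J^+]\le\mu_e[(h_Id_I)^-h_J^+]+\mu_e[h_I^-(h_Jd_J)^+].
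\]
By Lemma \ref{lem:key} we have $0\preceq h_Id_I\preceq L\delta$ and
$0\preceq h_I\preceq1$, and likewise for $J$. By Lemma \ref{lem:product}(ii),
each term on the right is then at most $L\delta\,x_e$.
\end{proof}

\subsection{Passing monotone functions across an arc}

Let $C$ be a positive integer and put $M:=8CL$. A {\em staircase\/} is a
nondecreasing function $g:R\to\{0,1,\dots,3C\}$. Its level sets are at most $4C$
intervals, and each of these is a disjoint union of at most $2L$ dyadic
intervals. For every staircase $g$ we can therefore fix a partition $\Ical_g$ of
$R$ into at most $M$ dyadic intervals $I$, on each of which $g$ has a constant
value $g(I)$. Define
\[
\hat g:=\sum_{I\in\Ical_g}g(I)\,h_I .
\]
This is a linear combination of indicators of cells. When $g$ is constant we
take $\Ical_g=\{R\}$, so that $\hat g=g$.

\begin{lemma}\label{lem:arc}
Assume that $2M\delta\le1$, and let $(x,\mu)$ satisfy \eqref{eq:agg}. Let $f$
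and $g$ be staircases, and let $\gamma\in[-C,C]$ be such that
$g^+-f^-\ge\gamma$ on $\Omega_e$. Then
\[
\mu_e[\hat g^+-\hat f^-]\ge(\gamma-26CLM^2\delta)\,x_e .
\]
\end{lemma}

\begin{proof}
Let $S_f:=\sum_{I\in\Ical_f}h_I$ and $S_g:=\sum_{J\in\Ical_g}h_J$, and consider
the function on $\Omega_e$ given by
\[
\Delta:=\sum_{I\in\Ical_f}\sum_{J\in\Ical_g}(g(J)-f(I)-\gamma)\,h_I^-h_J^+
=S_f^-\hat g^+-\hat f^-S_g^+-\gamma S_f^-S_g^+ .
\]
Every $\mu_e[h_I^-h_J^+]$ is nonnegative by Lemma \ref{lem:product}. The
coefficient $g(J)-f(I)-\gamma$ is nonnegative if $(I,J)$ is compatible with $e$,
and it is always at least $-4C$. Lemma \ref{lem:incompatible} therefore gives
\begin{equation}\label{eq:Delta}
\mu_e[\Delta]\ge-8CLM^2\delta\,x_e .
\end{equation}
Next, we have the identity
\begin{equation}\label{eq:identity}
\hat g^+-\hat f^--\gamma
=\Delta-(S_f-1)^-\hat g^++\hat f^-(S_g-1)^++\gamma\,(S_f^-S_g^+-1).
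\end{equation}
Put $\kappa:=2M\delta\le1$. By Lemma \ref{lem:partition},
$0\preceq S_g-1\preceq\kappa$ and $0\preceq\hat g\preceq3CS_g\preceq6C$, and the
same relations hold for $f$. Applying Lemma \ref{lem:product}(ii), and writing
$S_f^-S_g^+-1=(S_f-1)^-S_g^++(S_g-1)^+$, we obtain
\begin{gather*}
\mu_e[(S_f-1)^-\hat g^+]\le6C\kappa\,x_e,\qquad
\mu_e[\hat f^-(S_g-1)^+]\ge0,\\
0\le\mu_e[S_f^-S_g^+-1]\le3\kappa\,x_e .
\end{gather*}
When $\mu_e$ is applied to \eqref{eq:identity}, the last three terms thus
contribute at least $-9C\kappa x_e=-18CM\delta x_e$. Together with
\eqref{eq:Delta}, this proves the lemma.
\end{proof}

\subsection{\boldmath Aggregation enlarges the projection by at most $\eps$}
\label{sub:final}

To make the size independent of the weights, we use the following result of
Frank and Tardos \cite{FT}. Given a rational vector $u$ of dimension $\nu$ and a
positive integer $N$, one can compute in polynomial time an integer vector
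$\bar u$ with $\|\bar u\|_\infty\le2^{4\nu^3}N^{\nu(\nu+2)}$ such that
$u\tran z$ and $\bar u\tran z$ have the same sign for all integer $z$ with
$\|z\|_1\le N-1$. We are now ready for the main result.

\begin{theorem}\label{thm:main}
Let $\Pcal$ be as in Section \ref{sec:disj}, where the weights and the budget
may be any nonnegative rational numbers, and let $0<\eps\le1$. There is a
polytope $\Qcal\subseteq[0,1]^A$ with
\[
\Pcal\ \subseteq\ \Qcal\ \subseteq\ \Pcal+[-\eps,\eps]^A
\]
that has an extended formulation of size polynomial in $m$ and $1/\eps$. The
formulation can be constructed deterministically in time polynomial in the input
length and $1/\eps$.
\end{theorem}

\begin{proof}
Apply the Frank--Tardos result to $u=(w,b)$ with $N=m+2$. This preserves
nonnegativity and the set of feasible paths, so we may assume that the data are
integers and that $L=O(m^3)$. Let $C:=\lceil(m+1)/\eps\rceil$ and $M:=8CL$, and
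let $T$ be the least positive integer for which
\[
\delta=L(3/4)^T\le\frac1{26\,mCLM^2}.
\]
Then $2^T$ is polynomial in $m$ and $1/\eps$, and hence so are $|\Vcal|$ and
$31^k$ for the family \eqref{eq:family}. Take $\Qcal:=\Qcal(\Vcal)$. By Theorem
\ref{thm:elim}, only the inclusion $\Qcal\subseteq\Pcal+[-\eps,\eps]^A$ remains
to be proved. Let $(x,\mu)$ satisfy \eqref{eq:agg}.

Suppose first that $c\in\Rbb^A$ is integral with $\|c\|_1\le C$, and let $c^*$
be the maximum of $c(\pi):=\sum_{e\in\pi}c_e$ over the feasible paths. We claim
that
\begin{equation}\label{eq:integral}
c\tran x\le c^*+1 .
\end{equation}
For each node $v\ne\tau$ and $r\in R$, define
\[
g_v(r):=\max\{\,c(\pi)+C+C\,[w(\pi)\le r]:\pi\mbox{ is a $\sigma$--$v$ path}\,\},
\]
and let $g_\tau$ be the constant $c^*+2C$. All of these functions are
staircases, and $g_\sigma$ is the constant $2C$. For every arc $e=(u,v)$ we have
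\begin{equation}\label{eq:bellman}
g_v(r+w_e)\ge g_u(r)+c_e\qquad\forall\ r\in\Omega_e .
\end{equation}
To see this, let $\pi$ attain the maximum that defines $g_u(r)$, and let $\pi'$
be $\pi$ followed by $e$. If $v\ne\tau$, then \eqref{eq:bellman} holds because
$w(\pi')\le r+w_e$ is equivalent to $w(\pi)\le r$. If $v=\tau$ and
$w(\pi)\le r$, then $\pi'$ is feasible, and the right side of
\eqref{eq:bellman} is $c(\pi')+2C\le c^*+2C$. If $v=\tau$ and $w(\pi)>r$, the
right side is $c(\pi')+C$. This is at most $c^*+2C$, since the values of any two
paths differ by at most $\|c\|_1\le C$.

By \eqref{eq:bellman}, Lemma \ref{lem:arc} and the choice of $T$,
\[
\mu_e[\hat g_v^+]-\mu_e[\hat g_u^-]\ge(c_e-1/m)\,x_e
\qquad\forall\ e=(u,v)\in A.
\]
Sum these inequalities over all arcs. Each $\hat g_v$ is a linear combination of
indicators of cells, so by \eqref{eq:aggcons} the terms belonging to each inner
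node cancel. Since $x$ is a unit flow, what remains on the left is
$g_\tau-g_\sigma=c^*$. The right side is at least $c\tran x-1$, and
\eqref{eq:integral} follows.

Now let $c$ be any real vector with $\|c\|_1=1$. Round the entries of $Cc$
toward zero to obtain an integer vector $\bar c$, so that $\|\bar c\|_1\le C$
and $\|Cc-\bar c\|_1\le m$. Let $\bar x$ maximize $\bar c$ over $\Pcal$. Using
\eqref{eq:integral} for $\bar c$, and $\|x-\bar x\|_\infty\le1$, we find
\[
C\,c\tran(x-\bar x)\le\bar c\tran(x-\bar x)+m\le1+m\le C\eps .
\]
Thus no hyperplane strictly separates $x$ from the polytope
$\Pcal+[-\eps,\eps]^A$, and $x$ belongs to it.
\end{proof}

\section{Packing, covering and switching variables}\label{sec:appl}

We next convert the distance bound into bounds on the integrality gap. The
following theorem answers the two questions in the Introduction. For packing we
make the usual assumption that $w_i\le b$ for all $i$, since any other variable
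is fixed at zero.

\begin{theorem}\label{thm:gap}
Let $0<\eps\le1$.
\begin{enumerate}
\item[(i)] There is a polytope $\Qcal\supseteq\Kcal^\le$ with
$\max_{x\in\Qcal}c\tran x\le(1+\eps)\max_{x\in\Kcal^\le}c\tran x$ for all
$c\ge0$.
\item[(ii)] If $\Kcal^\ge\ne\emptyset$, there is a polytope
$\Qcal\supseteq\Kcal^\ge$ with
$\min_{x\in\Qcal}c\tran x\ge(1-\eps)\min_{x\in\Kcal^\ge}c\tran x$ for all
$c\ge0$.
\end{enumerate}
In both cases $\Qcal$ has an extended formulation of size polynomial in $n$ and
$1/\eps$, which can be constructed in time polynomial in the input length and
$1/\eps$. Part (ii) also holds with $\Pcal$ and $m$ in place of $\Kcal^\ge$ and
$n$.
\end{theorem}

\begin{proof}
Let $\Kcal$ be the polytope in question. Apply Theorem \ref{thm:main} with
$\eps/n$ in place of $\eps$, using the graphs of Section \ref{sec:disj}, and
project. This gives $\Qcal\subseteq[0,1]^n$ with
$\Kcal\subseteq\Qcal\subseteq\Kcal+[-\eps/n,\eps/n]^n$. The optimal values of
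any objective $c$ over $\Qcal$ and $\Kcal$ then differ by at most
$\eps\|c\|_\infty$. In case (i), all unit vectors are feasible, so
$\|c\|_\infty$ is at most the maximum of $c$ over $\Kcal$.

In case (ii), let $c^*$ be the minimum of $c$ over $\Kcal$, and put
$\bar c_i:=\min\{c_i,c^*\}$. The minimum of $\bar c$ over $\Kcal$ is still
$c^*$, because a 0/1 vector that uses a truncated coefficient costs at least
$c^*$. For $x\in\Qcal$ we have $x\ge0$, and so
$c\tran x\ge\bar c\tran x\ge c^*-\eps\|\bar c\|_\infty\ge(1-\eps)c^*$. The same
argument applies to $\Pcal$.
\end{proof}

The path form of the result also handles continuous variables that are switched
on and off, as in \cite{AB}, and are coupled by a demand constraint. Let
$w_1,\dots,w_n$ and $d$ be positive integers with $d\le W:=\sum_iw_i$, and
define
\[
\Scal:=\{(x,X,y)\in\Rbb^{3n}: 0\le x\le y\in\{0,1\}^n,\ \ w\tran x\ge d,\ \
X_i=x_i^2\ \ \forall\ i\}.
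\]
A nonnegative linear objective on $\Scal$ gives each unit a fixed charge and a
convex quadratic operating cost. Without $X$ this is the single-node
fixed-charge flow set, for which \cite{BFHS} gives gap $2+\eps$ in
quasi-polynomial size.

\begin{theorem}\label{thm:switch}
For $0<\eps\le1$ there is a polyhedron $\Qcal\supseteq\Scal$ over which the
minimum of every nonnegative linear objective is at least $1-\eps$ times its
minimum over $\Scal$. An extended formulation of $\Qcal$ can be constructed in
time polynomial in $n$, $\log W$ and $1/\eps$.
\end{theorem}

\begin{proof}
Let $\eta:=1/\lceil5/\eps\rceil$ and $\theta:=\eta/(2W)$. Let $\Xi$ consist of
zero and the numbers $(1+\eta)^{-l}$, $l=0,1,\dots$, that are at least $\theta$.
Let $\Scal'$ be the set of points in $\Scal$ with $x\in\Xi^n$. We claim that for
each $p=(x,X,y)\in\Scal$ there is a point $p'\in\Scal'$ with
$p'\le(1+\eta)^4p$.

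Set $\tilde x_i:=0$ if $x_i<\theta$, and $\tilde x_i:=\min\{1,(1+\eta)x_i\}$
otherwise. Let $d':=d-\sum_{i:\tilde x_i=1}w_i$, which is an integer. If
$d'\le0$, then $w\tran\tilde x\ge d$. If $d'\ge1$, then the indices with
$0<\tilde x_i<1$ contribute at least $d'-\theta W=d'-\eta/2$ to $w\tran x$. They
therefore contribute at least $(1+\eta)(d'-\eta/2)\ge d'$ to $w\tran\tilde x$,
and again $w\tran\tilde x\ge d$. Round each $\tilde x_i$ up to the nearest
element of $\Xi$. The resulting vector $x'$ meets the demand and satisfies
$x'\le(1+\eta)^2x$ and $x'\le y$. With $y$ unchanged, it gives the required
point $p'$.

Now take nodes $0,\dots,n$, with one arc from $i-1$ to $i$ for each choice of
$(x_i,y_i)$ in $\{(0,0)\}\cup(\Xi\times\{1\})$. Give this arc the weight
$w_i(1-x_i)$, and let the budget be $W-d$. The number of arcs and the encoding
length of the weights are polynomial in $n$, $\log W$ and $1/\eps$. The set
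$\Scal'$ is the image of the incidence vectors of the feasible paths under a
nonnegative matrix $B$. Let $\Qcal'$ be the relaxation given by Theorem
\ref{thm:gap}(ii) for this graph with accuracy $\eta$, and put
\[
\Qcal:=(1+\eta)^{-4}B\Qcal'+\Rbb^{3n}_+ .
\]
The claim shows that $\Scal\subseteq\Qcal$. Since $\Scal'\subseteq\Scal$, the
minimum of a nonnegative objective over $\Qcal$ is at least
$(1+\eta)^{-4}(1-\eta)\ge1-5\eta\ge1-\eps$ times its minimum over $\Scal$.
\end{proof}

\section{An interpretation by protocols}\label{sec:interp}

Extended formulations correspond to nonnegative factorizations of slack matrices
\cite{Yannakakis}, and hence to randomized communication protocols with
nonnegative output that compute the slack in expectation \cite{FFGT}. This is
the route taken in \cite{BFHS}. In these terms, one player knows the objective
and thus the steps of $g_v$, while the other knows the path and thus $r$. They
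need to compare large integers.

Several ingredients of Section \ref{sec:cells} are familiar from that setting.
Comparing integers through randomized equality tests on their leading digits is
a standard technique \cite{Nisan}. Hashing a long string by repeatedly
compressing short blocks is due to Wegman and Carter \cite{WC}. Recovering from
occasional failures by a random walk with drift is the idea behind noisy binary
search \cite{FRPU}. A protocol with small error probability is not enough for
our purpose, however. The expected output must equal the slack of a relaxed
inequality exactly, so the difference between the error bound and the actual
error probability needs a small nonnegative factorization of its own. Lemma
\ref{lem:key} supplies one. This is possible because the backup copies in
\eqref{eq:hash} let each round use a constant number of random bits and be
analyzed by reading four entries.

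Theorem \ref{thm:main} is limited in two directions. First, maximizing
$\sum_ix_i$ subject to two knapsack constraints is NP-hard
\cite[Section 9.4]{KPP}. A polynomial-time construction of the same quality for
two constraints would therefore imply P $=$ NP.

Second, $1/\eps$ cannot be replaced by $\log(1/\eps)$. This follows by combining
an encoding in the style of \cite{PV} with a lower bound of Braun, Fiorini,
Pokutta and Steurer \cite{BFPS}. For $u\in\{0,1\}^\nu$ let
$\ell_u(v,Y):=\sum_iu_iv_i-2\sum_{i<j}u_iu_jY_{ij}$. This function is at most
one at each point $(v,(v_iv_j)_{i<j})$ with $v\in\{0,1\}^\nu$. By \cite{BFPS},
if a polyhedron contains all of these points and satisfies $\ell_u\le2$ for all
$u$, then its extended formulations have size $2^{\Omega(\nu)}$. Consider the
$n=\nu^2$ binary variables $x=(v,Y,Z)$ and the equations
$v_i+v_j-2Y_{ij}-Z_{ij}=0$, $i<j$, which force $Y_{ij}=v_iv_j$. Their left sides
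are at most three in absolute value. Multiplying them by $1,4,4^2,\dots$ and
adding thus gives one equation $a\tran x=0$ with the same binary solutions. Up
to complementing variables, $\Kcal:=\conv\{x\in\{0,1\}^n:a\tran x\le0\}$ is a
knapsack polytope, and $\ell_u+\nu\,a\tran x\le1$ is valid for it. Let
$\eps:=1/(\nu^2+\nu\|a\|_1)$, so that $\log(1/\eps)=O(n)$. If
$\Kcal\subseteq\Qcal\subseteq\Kcal+[-\eps,\eps]^n$, then $\ell_u\le2$ on
$\Qcal\cap\{x:a\tran x=0\}$, and so every extended formulation of $\Qcal$ has
size $2^{\Omega(\sqrt n)}$.

We have made no attempt to reduce the degree of the polynomial in Theorem
\ref{thm:main}. It remains open how small this degree can be, and in particular
whether a formulation can come close to the running time of the known
approximation schemes.

\end{document}
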